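\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\ii}{\mathbf i}
\newcommand{\HH}{\mathcal H}
\newcommand{\BB}{\mathbb B}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\Lie}{Lie}

\title[Completeness of the elliptic Bethe ansatz]{Completeness of the elliptic Bethe ansatz for all simple Lie algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

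\begin{document}

\begin{abstract}
We prove that the Bethe ansatz built on the canonical elliptic differential form is complete. This holds for every simple Lie algebra, every tensor product of finite dimensional irreducible modules, and every elliptic curve with marked points. The joint spectrum of the Hamiltonians is the variety of opers on the curve without local monodromy, and the eigenspace of a generic point of the spectrum has a basis of Bethe eigenfunctions. As an application we prove, for all finite dimensional modules, the completeness conjecture made by Felder and Varchenko in 1995.
\end{abstract}

\maketitle

\section{Introduction}

Fix a simple Lie algebra $\g$ of rank $r$ with Cartan subalgebra $\h$ and Weyl group $W$. Attach finite dimensional irreducible $\g$-modules to $n$ points of an elliptic curve, and denote their tensor product by $V$. To these data Felder and Varchenko \cite{FV1} assigned a master function $\Phi(t)$, depending on $\xi\in\h^*$, and a function $\Theta(t,\lambda)$, $\lambda\in\h$, with values in the zero weight space $V[0]$. The latter is the coefficient of the canonical elliptic differential form, whose Poincar\'e-Birkhoff-Witt expansions were found by Felder, Rim\'anyi and Varchenko \cite{FRV}. If $t$ is a critical point of $\Phi$, then
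\begin{equation}\label{bethe}
\psi_{t,\xi}(\lambda)=e^{\xi(\lambda)}\,\Theta(t,\lambda)
\end{equation}
is an eigenfunction of the elliptic Gaudin Hamiltonians. For $n=1$ these are the Hamiltonians of the elliptic Calogero-Moser model with spin.

Does formula (\ref{bethe}) give enough eigenfunctions? For the trigonometric degeneration this was conjectured in \cite[Conjecture 5.2]{FV2}. That paper proves the conjecture, and an elliptic counterpart, for symmetric powers of the vector representation and for the adjoint representation of $sl_N$. The first of these cases implies the algebraic integrability of the scalar model \cite{BEG}. For $sl_2$ the problem goes back to Hermite; see also \cite{FS,ThV}.

In genus zero, spectra of Gaudin models have been described by ordinary differential operators and by opers \cite{MTV,FFRy}. Such descriptions do not answer the question. An oper may correspond to a configuration in which the variables $t_j$ collide with each other or with a marked point, and then $\Phi$ and $\Theta$ are undefined. In the rational model without the parameter $\xi$, the Bethe ansatz can fail in this way for all positions of the marked points \cite{MV}.

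In this paper we prove completeness for all $\g$ and $V$, on every marked elliptic curve (Theorem \ref{main}). We identify the algebra of Hamiltonians with the ring of functions on an $r$-dimensional variety of opers. A generic point of this variety has an eigenspace of dimension $|W|$, spanned by functions (\ref{bethe}) at nondegenerate critical points. Genericity of the eigenvalue is needed already for the Lam\'e equation.

We start from the theorem of Feigin, Frenkel and Rybnikov \cite{FFRy}, and the main work is to exclude the two kinds of collisions. Collisions with a marked point are excluded by a sign rule for products of Bethe roots, which comes from comparing the different trigonometric limits of the canonical elliptic form. Collisions among the $t_j$ are reduced to one explicit problem for each positive root.

Section 2 contains the definitions and the statements. The sign rule is proved in Section 3. In Section 4 we study critical points in the absence of marked points, and in Section 5 we treat one marked point on the affine line. The elliptic theorem is deduced in Section 6, and the conjecture of \cite{FV2} in Section 7. The higher Hamiltonians are constructed in the Appendix.

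\section{Bethe eigenfunctions and opers}

\subsection{The master function and the canonical form}
Let $R_+$ be the set of positive roots, $\alpha_1,\dots,\alpha_r$ the simple roots, $\omega_1,\dots,\omega_r\in\h$ the dual basis, and $\rho$ half the sum of the positive roots. Fix an invariant form $(\ ,\ )$, positive on the real span of the roots. Fix a Chevalley basis with $[e_\alpha,f_\alpha]=\alpha^\vee$, $\alpha\in R_+$. The Shapovalov form on a tensor product of highest weight modules is denoted by $S$. It makes $e_\alpha$ and $f_\alpha$ adjoint on each factor.

Let $\theta(x)$ be the odd Jacobi theta function for the lattice $\Z+\Z\tau$, and put
\[
\zeta=\frac{\theta'}{\theta},\qquad \sigma_w(x)=\frac{\theta(w-x)\theta'(0)}{\theta(w)\theta(x)},\qquad \varphi(w,x)=\partial_w\sigma_w(x).
\]
Then $\sigma_w(x+\tau)=e^{2\pi\ii w}\sigma_w(x)$ and $\sigma_{w+\tau}(x)=e^{2\pi\ii x}\sigma_w(x)$.

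Let $z_1,\dots,z_n$ be distinct modulo the lattice. Attach to $z_a$ a module generated by a highest weight vector $v_a$ of weight $\Lambda_a$. A \emph{configuration} is a tuple $t=(t_1,\dots,t_k)$ in which each $t_j$ carries a simple root $\beta_j$, its \emph{color}. We identify configurations that differ by renumbering. For $\sum\beta_j=\sum\Lambda_a$ put
\[
\Phi(t)=\sum_{j<l}(\beta_j,\beta_l)\log\theta(t_j-t_l)-\sum_{j,a}(\beta_j,\Lambda_a)\log\theta(t_j-z_a)+\sum_j(\beta_j,\xi)t_j .
\]
\emph{For every master function in this paper, the coordinates of a critical point are required to be distinct from each other and from the marked points.} In the elliptic case this is understood modulo the lattice.

The function $\Theta(t,\lambda)$ is a sum over all ways to distribute $1,\dots,k$ into $n$ ordered strings. Each summand is a tensor product, to which the $a$th string $(j_1,\dots,j_m)$ contributes the factor
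\[
\sigma_{w_1}(t_{j_1}-t_{j_2})\,\sigma_{w_2}(t_{j_2}-t_{j_3})\cdots\sigma_{w_m}(t_{j_m}-z_a)\ f_{\beta_{j_1}}\cdots f_{\beta_{j_m}}v_a ,
\]
where $w_l=(\beta_{j_1}+\dots+\beta_{j_l})(\lambda)$. For a critical point $t$ we call (\ref{bethe}) a \emph{Bethe eigenfunction}.

Let $z_{ab}=z_a-z_b$, let $\triangle$ be the Laplacian on $\h$, and let $h_1,\dots,h_r$ be an orthonormal basis of $\h$. The Knizhnik-Zamolodchikov-Bernard operator is
\begin{multline*}
H=-\triangle-\frac12\sum_{a,b,i}\frac{\theta''}{\theta}(z_{ab})\,h_i^{(a)}h_i^{(b)}\\
+\sum_{a,b}\sum_{\alpha\in R_+}\frac{(\alpha,\alpha)}2\Big(\varphi(\alpha(\lambda),z_{ab})\,e^{(a)}_\alpha f^{(b)}_\alpha+\varphi(-\alpha(\lambda),z_{ab})\,f^{(a)}_\alpha e^{(b)}_\alpha\Big).
\end{multline*}

\begin{theorem}[\cite{FV1}, see also \cite{KT2}]\label{fv}
For arbitrary highest weight modules, a Bethe eigenfunction satisfies $H\psi_{t,\xi}=\ep\,\psi_{t,\xi}$ for some $\ep\in\CC$.
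\end{theorem}

\subsection{Opers}
A general reference is \cite{F}. Let $\check G$ be the simply connected group whose Lie algebra is Langlands dual to $\g$. This Lie algebra has Cartan subalgebra $\h^*$ and generators $E_i,F_i$, with $[E_i,F_i]=\alpha_i$ and $[u,E_i]=\la u,\alpha_i^\vee\ra E_i$ for $u\in\h^*$. Let $B\supset N$ and $B_-\supset N_-$ be the upper and lower Borel subgroups with their unipotent radicals. Put $F=\sum F_i$. Let $\Delta_i(g)$ be the diagonal matrix element of $g\in\check G$ at the highest vector $\mathsf v_i$ of the fundamental representation with highest weight $\omega_i$.

Choose real elements $I_1,\dots,I_r\in\Lie N$, homogeneous of heights $d_j-1$, which span a complement to $[F,\Lie N]$ in $\Lie B$. Let $A=F+b(x)$, with $b(x)\in\Lie B$. A unique gauge transformation $A\mapsto \mathsf n^{-1}A\mathsf n+\mathsf n^{-1}\mathsf n'$, $\mathsf n(x)\in N$, takes $A$ to the form $F+\sum q_j(x)I_j$. Both $\mathsf n$ and the $q_j$ are differential polynomials in $b$. The tuple $q=(q_1,\dots,q_r)$ is called an \emph{oper}.

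If $b=u$ takes values in $\h^*$, we write $q=q[u]$. This is the \emph{Miura transformation}. We have
\[
q_j[u]=P_j(u)+(\text{terms containing derivatives of }u),
\]
where $P=(P_1,\dots,P_r)$ are free generators of $\CC[\h^*]^W$. The expression $q_j[u]$ is homogeneous of degree $d_j$ if $u^{(m)}$ is given degree $m+1$.

\begin{definition}
Let $\Lambda$ be dominant integral. An oper has type $\Lambda$ at $z$ if a gauge transformation $\mathsf n(x)(x-z)^\Lambda$, with $\mathsf n$ meromorphic, takes it to the form
\[
\textstyle\sum_i(x-z)^{\la\Lambda,\alpha_i^\vee\ra}F_i+b(x),
\]
where $b(x)\in\Lie B$ is holomorphic at $z$.
\end{definition}

Equivalently, $q_j$ has a pole of order at most $d_j$ with a prescribed coefficient of $(x-z)^{-d_j}$, and the Laurent coefficients satisfy $|R_+|$ further polynomial equations \cite{FFRy}. These equations say that the local monodromy is central, and it then equals $e^{-2\pi\ii\Lambda}$. The conditions are invariant under rescaling of $x-z$.

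\begin{lemma}[cf.\ \cite{FFRe}]\label{local}
\begin{enumerate}
\item If $u+\Lambda/(x-z)$ is regular at $z$, then $q[u]$ has type $\Lambda$ at $z$.
\item If $u=\alpha_i/(x-t)+u_0(x)$, with $u_0$ regular at $t$ and $(u_0(t),\alpha_i)=0$, then $q[u]$ is regular at $t$.
\item If $u$ is rational and $u(\infty)=\mu$ is regular, then $u$ is determined by $\mu$ and $q[u]$.
\end{enumerate}
The same holds for first order deformations of $u$ and $t$.
\end{lemma}

\begin{proof}
For (1) apply $(x-z)^\Lambda$. For (2) apply $\exp(E_i/(x-t))$, which gives $F+u_0+\la u_0,\alpha_i^\vee\ra E_i/(x-t)$. For (3), the leading coefficient at $\infty$ of the difference of two such functions is killed by all the $dP_j(\mu)$, and these are linearly independent.
\end{proof}

\subsection{The statements}
Let $V=V_{\Lambda_1}\otimes\dots\otimes V_{\Lambda_n}$ be a product of finite dimensional irreducible modules, with $d=\dim V[0]>0$. Let $\mathcal L$ be the space of tuples $q$ of elliptic functions such that $q_j$ has poles only at the $z_a$, of order at most $d_j$. Let $\Op\subset\mathcal L$ be the subvariety of opers that have type $\Lambda_a$ at each $z_a$. Put
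\[
u_{t,\xi}(x)=\xi+\sum_j\beta_j\,\zeta(x-t_j)-\sum_a\Lambda_a\,\zeta(x-z_a).
\]
The equation $\partial\Phi/\partial t_j=0$ is the condition in Lemma \ref{local}(2). Hence $q[u_{t,\xi}]\in\Op$ for every critical point $t$.

\begin{proposition}\label{ham}
For each $j$ and each unmarked point $x$ there is a differential operator $\HH_j(x)$ on $V[0]$-valued functions of $\lambda$ such that
\[
\HH_j(x)\,\psi_{t,\xi}=q_j[u_{t,\xi}](x)\,\psi_{t,\xi}
\]
for all Bethe eigenfunctions. Its coefficients are holomorphic wherever no $\alpha(\lambda)$, $\alpha\in R_+$, belongs to the lattice.
\end{proposition}

These are the Hamiltonians that come from the center of the affine algebra at the critical level; see the Appendix. Let $\mathcal U\subset\h$ be a small ball around a generic point. For $q\in\mathcal L$ let $\Sol(q)$ be the space of holomorphic maps $\psi:\mathcal U\to V[0]$ with $\HH_j(x)\psi=q_j(x)\psi$ for all $j$ and $x$. Fix an unmarked point $x_0$.

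\begin{theorem}\label{main}
For all $\g$, $V$, $\tau$ and $z_1,\dots,z_n$ the following statements hold.
\begin{enumerate}
\item The operators $\HH_j(x)$ commute and generate an algebra isomorphic to $\CC[\Op]$. We have $\Sol(q)\neq0$ if and only if $q\in\Op$.
\item The variety $\Op$ has pure dimension $r$. The map $\pi:\Op\to\CC^r$, $q\mapsto q(x_0)$, is finite of degree $d$.
\item For $q$ in a dense Zariski open subset of $\Op$, the space $\Sol(q)$ has a basis of $|W|$ Bethe eigenfunctions, attached to nondegenerate critical points.
\item For $c\in\CC^r$ outside an algebraic hypersurface, the solution space of the system $\HH_j(x_0)\psi=c_j\psi$, $j=1,\dots,r$, has a basis of $|W|d$ Bethe eigenfunctions.
\end{enumerate}
\end{theorem}

The theorem will be deduced from a statement about one marked point. For a configuration with any number of points of each color, let
\[
\Phi^\Lambda_\mu(t)=\sum_{j<l}(\beta_j,\beta_l)\log(t_j-t_l)-\sum_j(\beta_j,\Lambda)\log t_j+\sum_j(\beta_j,\mu)t_j .
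\]
Define $\Theta^0(t)\in V_\Lambda$ in the same way as $\Theta$, with $n=1$, $z_1=0$, and $1/x$ in place of $\sigma_w(x)$.

\begin{theorem}\label{one}
Let $\Lambda$ be dominant integral. For $\mu$ outside an algebraic hypersurface, $\Phi^\Lambda_\mu$ has exactly $\dim V_\Lambda$ critical points, counted over all colorings. They are nondegenerate, and their vectors $\Theta^0(t)$ form a basis of $V_\Lambda$.
\end{theorem}

\section{Trigonometric limits of the canonical form. A sign rule}

\subsection{Walls}
In this section $M$ is the tensor product of the Verma modules with highest weights $\Lambda_1,\dots,\Lambda_n$, and the weight $\nu=\sum\Lambda_a-\sum\beta_j$ is arbitrary. Let $T=(T_1,\dots,T_k)$ be a critical point of
\[
\Psi(T)=\sum_{j<l}(\beta_j,\beta_l)\log(T_j-T_l)-\sum_{j,a}(\beta_j,\Lambda_a)\log(T_j-Z_a)-\sum_j(\beta_j,\Lambda)\log T_j ,
\]
where the marked points $0,Z_1,\dots,Z_n$ are distinct.

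Let $\Gamma$ consist of the positive roots and of all nonempty subsums of $\beta_1+\dots+\beta_k$. A \emph{wall} is a hyperplane $\gamma(p)=m$ in $\h_\RR$, with $\gamma\in\Gamma$ and $m\in\Z$. For $p$ on no wall we define $\Omega_p\in M[\nu]$ by the formula for $\Theta$, with each factor $\sigma_{\gamma(\lambda)}(t_j-t_l)$ replaced by $\bar\sigma_{\gamma(p)}(T_j/T_l)$, and likewise for $t_j-z_a$. Here
\[
\bar\sigma_w(X)=\frac{X^{\lfloor w\rfloor+1}}{X-1}.
\]
For $\alpha\in R_+$ and $m\in\Z$ put
\[
e_{\alpha,m}=\sum_aZ_a^me_\alpha^{(a)},\qquad f_{\alpha,m}=\sum_aZ_a^{-m}f_\alpha^{(a)},\qquad \ell_\alpha=\la\Lambda+\nu+\rho,\alpha^\vee\ra .
\]
We assume that all $\ell_\alpha$ are positive, and define operators on $M[\nu]$ by
\[
\BB_{\alpha,m}=\sum_{j\ge0}\frac{(-1)^j\,f_{\alpha,m}^{\,j}\,e_{\alpha,m}^{\,j}}{j!\,(\ell_\alpha+1)\cdots(\ell_\alpha+j)} .
\]

Operators of this form are the factors of the dynamical Weyl group \cite{TV,EV}. Related scattering matrices appear in \cite[Section 6]{FV2}, and for $sl_N$ the next proposition is close to the difference equations proved in \cite{MaV}. Our proof uses the elliptic equation, and it applies to all affine walls in all types.

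\begin{proposition}\label{cross}
Let $n\ge k$. Let $p$ lie on exactly one wall, and let $p_-,p_+$ be nearby points below and above that wall. If the wall is $\alpha=m$ with $\alpha\in R_+$ and $m\in\Z$, then $\Omega_{p_+}=\BB_{\alpha,m}\Omega_{p_-}$. For every other wall, $\Omega_{p_+}=\Omega_{p_-}$.
\end{proposition}

\begin{proof}
\emph{An elliptic deformation.} Add a marked point $Z_0$ near $0$, carrying the Verma module with highest weight $\Lambda_0=-\nu$. The total weight is now zero. Write $T_j=e^{2\pi\ii t_j}$ and $Z_a=e^{2\pi\ii z_a}$, and put $\xi=-2\pi\ii(\Lambda+\nu+\rho)$. Let first $\tau\to\ii\infty$ and then $Z_0\to0$. Since $\zeta(x)\to\pi\cot\pi x$, the derivative $\partial\Phi/\partial t_j$ tends to $2\pi\ii\,T_j\,\partial\Psi/\partial T_j=0$.

Vary the weights $\Lambda_0,\dots,\Lambda_n$, keeping their sum and $\xi$ fixed. The critical point equations are affine-linear in the weights. In the limit their linear part is, for each color, proportional to the matrix $\big(Z_a/(T_j-Z_a)\big)$. It has full row rank because $n\ge k$. So we can make $t$ exactly critical for $\Phi$, using weights that converge as $\tau\to\ii\infty$ and then tend to the original ones as $Z_0\to0$. We identify all Verma modules with $U(\mathfrak n_-)$.

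\emph{The limit $\tau\to\ii\infty$.} Let $w$ be real and $X=e^{2\pi\ii x}$. The product formula for $\theta$ gives, locally uniformly away from the poles,
\[
\frac{\sigma_{w\tau+w'}(x)}{2\pi\ii}\longrightarrow
\begin{cases}\bar\sigma_w(X),&w\notin\Z,\\[2pt]
X^w\Big(\dfrac X{X-1}+\dfrac{e^{2\pi\ii w'}}{1-e^{2\pi\ii w'}}\Big),&w\in\Z.\end{cases}
\]
Let $\gamma_0$ be the primitive positive vector of the root lattice that is constant on the wall. Put $y=e^{2\pi\ii\gamma_0(\lambda)}$ and $\vartheta=y\partial_y$. Then $(2\pi\ii)^{-k}\Theta(t,\tau p+\lambda)$ tends to a rational function $\Omega(y)$. Its values $\Omega(0)$ and $\Omega(\infty)$ are the vectors $\Omega_{p_+}$ and $\Omega_{p_-}$ for the $n+1$ marked points. We may assume that one of them is nonzero.

If the wall is $\alpha=m$, Theorem \ref{fv} becomes in the limit
\[
\Big(\vartheta^2-\ell_\alpha\vartheta-\frac{y}{(1-y)^2}\,C\Big)\Omega=\ep\,\Omega,\qquad C=f_{\alpha,m}e_{\alpha,m},
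\]
with a constant $\ep$. Evaluating at $0$ and $\infty$ gives $\ep=0$. In the variable $v=1/(1-y)$ the equation reads
\[
\big(v(v-1)\Omega'\big)'-\ell_\alpha\Omega'=C\,\Omega .
\]
So the coefficients of $\Omega=\sum a_jv^j$ satisfy
\[
a_{j+1}=-\frac{C-j(j+1)}{(j+1)(\ell_\alpha+j+1)}\,a_j .
\]
On vectors of weight zero, $\prod_{l<j}(C-l(l+1))=f_{\alpha,m}^{\,j}e_{\alpha,m}^{\,j}$. The series therefore terminates, and putting $v=1$ gives $\Omega(0)=\BB_{\alpha,m}\Omega(\infty)$.

For any other wall the term with $C$ is absent, and $\Omega$ is killed by a quadratic polynomial in $\vartheta$ with constant coefficients. It is then a polynomial in $y$. Being finite at $\infty$, it is constant.

\emph{The limit $Z_0\to0$.} Take the component of the identity along the highest vector of the added module. In $\BB_{\alpha,m}\Omega_{p_-}$ there are additional terms, in which $(Z_0^me_\alpha^{(0)})^j$, $j\ge1$, acts on a component of $\Omega_{p_-}$ of weight $\Lambda_0-j\alpha$ in that module. Such a component depends on $Z_0$ only through one factor $\bar\sigma_{j\alpha(p_-)}(T_l/Z_0)=O(Z_0^{1-jm})$. Hence the additional terms are $O(Z_0)$, and they disappear in the limit.
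\end{proof}

\subsection{Positivity}
For the rest of this section we assume:
\begin{equation}\label{hyp}
\begin{gathered}
n\ge k^2,\qquad Z_a>0,\qquad \Lambda\text{ is dominant integral},\\
\Lambda_a\text{ is real and }\la\Lambda_a,\alpha_i^\vee\ra\ge2k\text{ for all }a,i.
\end{gathered}
\end{equation}
Then $\nu$ is dominant, so $\ell_\alpha>0$. The form $S$ is positive definite on the real weight spaces of $M$ of depth at most $k$. Indeed, the Shapovalov determinant has no zeros in these depths on this convex set of highest weights, and the set contains dominant integral weights.

For $p\in\h_\RR$ let $\g_p$ be the reductive subalgebra spanned by $\h$ and the root spaces with $\alpha(p)\in\Z$. Let $\Pi_p$ be the product of the operators $\BB_{\alpha,0}$ over the positive roots of $\g_p$, taken in a convex order.

\begin{lemma}\label{psd}
The operator $\Pi_p$ on $M[\nu]$ is symmetric and positive semidefinite.
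\end{lemma}

\begin{proof}
Let $\rho_p$ be half the sum of the positive roots of $\g_p$. The weight $\Lambda'=\Lambda+\rho-\rho_p$ is dominant integral for $\g_p$. Let $L$ be the corresponding irreducible $\g_p$-module, with highest vector $v$. The Shapovalov form is positive definite on $(L\otimes M)[\Lambda'+\nu]$.

Let $\widetilde\Pi$ be the same product as $\Pi_p$, with $e_\alpha,f_\alpha$ now acting on $L\otimes M$. Since $\ell_\alpha=\la\Lambda'+\nu+\rho_p,\alpha^\vee\ra$, this is the extremal projector of Asherova, Smirnov and Tolstoy \cite{AST} on that weight space. By their theorem its image consists of $\g_p$-singular vectors. The image of $1-\widetilde\Pi$ lies in $\sum f_\alpha(L\otimes M)$, which is orthogonal to the singular vectors. Thus $\widetilde\Pi$ is an orthogonal projector.

It remains to see that $\Pi_p$ is the compression of $\widetilde\Pi$ to $v\otimes M$. Expand $\widetilde\Pi$ into terms acting separately on the two factors. The factor acting on $L$ is an ordered word $\prod f_\alpha^{a_\alpha}e_\alpha^{b_\alpha}$. Cut the order at some place. The $f_\alpha$ to the right of the cut and the $e_\alpha$ to its left span a Lie algebra. By induction, the right part of the word sends $v$ into the span of the vectors obtained from $v$ by the right $f_\alpha$. The adjoint of the left part has the same property for the left $f_\alpha$.

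The left and right roots are separated by a hyperplane. So only the component along $v$ at the cut contributes to the diagonal matrix element at $v$. As this holds at every cut, only the empty word contributes.
\end{proof}

\begin{theorem}[Sign rule]\label{sign}
Assume (\ref{hyp}), and let the critical configuration $T$ be invariant under complex conjugation. Then for every $i$
\[
\prod_{j:\ \beta_j=\alpha_i}T_j>0 .
\]
\end{theorem}

\begin{proof}
The vectors $\Omega_p$ are real. The operator adjoint to $\BB_{\alpha,m}$ is $\BB_{\alpha,-m}$. When $p$ crosses the wall $\alpha=m$ upwards, $-p$ crosses $\alpha=-m$ downwards. By Proposition \ref{cross}, the number
\[
K=S(\Omega_p,\Omega_{-p})
\]
is therefore independent of $p$.

Let $D_p$ multiply a tensor product of vectors of weights $\Lambda_a-\gamma_a$ by $\prod Z_a^{-\gamma_a(p)}$. This operator is real and symmetric. If $\alpha(p)\in\Z$, then $D_p\BB_{\alpha,0}D_{-p}=\BB_{\alpha,\alpha(p)}$. For $\omega\in\sum\Z\omega_i$ put $T^\omega=\prod T_j^{\beta_j(\omega)}$. From $\bar\sigma_{w+1}(X)=X\bar\sigma_w(X)$ we obtain
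\[
\Omega_{p+\omega}=T^\omega D_\omega\Omega_p .
\]

Now take $p=\omega/2$, a small regular dominant $\delta\in\h_\RR$, and $\Omega'=D_{-p}\Omega_{p-\delta}$. A minimal gallery from $p-\delta$ to $p+\delta$ crosses the root walls through $p$ in a convex order. Hence
\[
\Omega_{p+\delta}=D_p\Pi_p\Omega',\qquad \Omega_{-p-\delta}=T^{-\omega}D_{-\omega}\Omega_{p-\delta}=T^{-\omega}D_{-p}\Omega' .
\]
By Lemma \ref{psd},
\begin{equation}\label{key}
T^\omega K=S(\Pi_p\Omega',\Omega')\ge0 .
\end{equation}
For $\omega=0$ we have $\Pi_0\Omega'=\Omega_\delta$, so $K>0$ provided that $\Omega_\delta\ne0$. The theorem then follows from (\ref{key}) with $\omega=\omega_i$, because $T^{\omega_i}\ne0$.

To see that $\Omega_\delta\ne0$, choose distinct indices $a_1,\dots,a_k$. The coefficient in $\Omega_\delta$ of the vector $\prod f_{\beta_j}^{(a_j)}(v_1\otimes\dots\otimes v_n)$ is $Q(Z_{a_1},\dots,Z_{a_k})\prod T_j$, where
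\[
Q(x_1,\dots,x_k)=\sum_\varsigma\prod_j\frac1{T_{\varsigma(j)}-x_j}
\]
and $\varsigma$ runs over the color-preserving permutations. The polynomial $Q\prod_{j,l}(T_l-x_j)$ has degree less than $k$ in each variable, and it is nonzero at $x=T$. So it cannot vanish on a product of $k$ disjoint $k$-element subsets of $\{Z_a\}$.
\end{proof}

\begin{example}\rm
Let $\g=sl_2$ and $k=n=1$, and regard weights as numbers. Then $T=\Lambda Z/(\Lambda+\Lambda_1)$, and $\Omega_\delta=(T/Z)\,\Omega_{-\delta}$. This agrees with $\BB_{\alpha,0}=1-\Lambda_1/(\Lambda+\Lambda_1)$.
\end{example}

For $sl_N$, positivity statements of this kind were obtained by another method in the work of Karp and Purbhoo on disconjugacy \cite{KP}.

\section{Critical points without marked points}

\subsection{One configuration for each positive root}
Suppose that $\beta=\sum\beta_j$ and $(\mu,\beta)=0$. Then the function
\[
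\Phi_\mu(t)=\sum_{j<l}(\beta_j,\beta_l)\log(t_j-t_l)+\sum_j(\beta_j,\mu)t_j
\]
is invariant under simultaneous translation of the $t_j$.

\begin{lemma}\label{bound}
Let $\beta$ be a positive root. For $\mu$ in a dense Zariski open subset of $\beta^\perp$, the function $\Phi_\mu$ has a critical point.
\end{lemma}

\begin{proof}
The set of such $\mu$ is constructible. So it suffices to find one $\mu$ with a critical point that is nondegenerate modulo translations. We do this by induction on the rank, except for one root of $G_2$, which is treated directly and never occurs in the induction step. We may assume that $\beta$ has full support.

\emph{Paths.} Let $\beta=\alpha_1+\dots+\alpha_m$ be the sum along a path in the Dynkin diagram, and put $\delta_l=t_l-t_{l+1}$. Then
\[
\Phi_\mu=\sum_{l<m}\big((\alpha_l,\alpha_{l+1})\log\delta_l+(\mu,\alpha_1+\dots+\alpha_l)\,\delta_l\big).
\]
If all the partial sums $(\mu,\alpha_1+\dots+\alpha_l)$, $l<m$, are positive, there is a nondegenerate critical point with all $\delta_l>0$. In this case we call $\beta$ a \emph{$\mu$-path}.

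\emph{Rank two.} Let $\alpha_1$ be long and $m=-\la\alpha_1,\alpha_2^\vee\ra$. For $\beta=\alpha_1+l\alpha_2$, $l\le m$, place the point of color $\alpha_1$ at $0$ and take $\la\mu,\alpha_2^\vee\ra=1$. The critical point equations say that the monic polynomial $y=\sum a_jx^j$ of the other points satisfies $xy''+(x-m)y'=ly$. This is the linear system
\[
(l-j)a_j=(j+1)(j-m)a_{j+1},\qquad a_l=1 .
\]
It has a unique solution, and $a_0\ne0$. The roots are simple, because they are nonsingular points of the differential equation. The critical point is nondegenerate, because the linear system is.

The remaining root is $2\alpha_1+3\alpha_2$ in $G_2$, where $\beta^\perp$ is a line and one value of $\mu$ is enough. Take $(\alpha_2,\alpha_2)=2$, $(\mu,\alpha_1)=3$, $(\mu,\alpha_2)=-2$, and the roots of
\[
y_1=x^2+2,\qquad y_2=x^3+3x^2+6x+2 .
\]
These five roots are distinct. They form a critical point, because $y_2'/y_2=1+1/x$ at the roots of $y_1$, and $y_1y_2''-(3y_1'+2y_1)y_2'=-6(x+1)y_2$.

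\emph{Rank at least three.} We claim that there is a nonzero $\kappa\in\beta^\perp$ such that all simple roots of the subsystem $R_\kappa$ of roots orthogonal to $\kappa$ are $\kappa$-paths.

Suppose first that $\alpha_i$ and $\alpha_j$, $i\ne j$, have equal coefficients in $\beta$. Let $(\kappa,\alpha_i)=1$, $(\kappa,\alpha_j)=-1$, and $(\kappa,\alpha_l)=0$ otherwise. The simple roots of $R_\kappa$ are the $\alpha_l$, $l\ne i,j$, and the path from $i$ to $j$, since these $r-1$ roots are indecomposable in $R_\kappa$.

In all types other than $F_4$ the coefficients of the highest root are less than $r$, so such $i,j$ exist. In $F_4$ the only exception is $\beta=\alpha_1+3\alpha_2+4\alpha_3+2\alpha_4$. There we let $\kappa$ take the values $1,-1,0,1$ on the simple roots. The simple roots of $R_\kappa$ are then $\alpha_3$, $\alpha_1+\alpha_2$ and $\alpha_4+\alpha_3+\alpha_2$. This proves the claim.

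Write $\beta=\sum_A\gamma_A$ as a sum of simple roots of $R_\kappa$, and divide the variables into clusters $A$ of total color $\gamma_A$. By induction, for some $\mu'\in\beta^\perp$ the master function $\Phi^{R_\kappa}_{\mu'}(x)$ of points $x_A$ with colors $\gamma_A$ has a critical point that is nondegenerate modulo translations. Put $\mu=s\kappa+\mu'$ and $t_j=x_A+\delta_j/s$ for $j\in A$, with one $\delta_j$ in each cluster equal to zero. Up to a constant,
\[
\Phi_\mu(t)=\sum_A\Phi_\kappa\big((\delta_j)_{j\in A}\big)+\Phi^{R_\kappa}_{\mu'}(x)+O(1/s),
\]
and the right side is holomorphic in $1/s$. The implicit function theorem gives the required critical point for large $s$.
\end{proof}

\subsection{Constant opers}

\begin{proposition}\label{const}
There is a closed subvariety $\Sigma\subset\h^*$ of codimension at least two with the following property. Let $\mu\notin\Sigma$ and $u=\mu+\sum_{j=1}^k\beta_j/(x-t_j)$, with arbitrary $t_j\in\CC$. If $q[u]$ is constant, then the $t_j$ are pairwise distinct.
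\end{proposition}

\begin{proof}
Let $\Sigma$ consist of the pairwise intersections of root hyperplanes and of the exceptional sets in Lemma \ref{bound}. Let $A=F+\mu$. It is a regular element, and its semisimple part $A_s$ is conjugate to $\mu$.

Since $q[u]=q[\mu]$, a rational gauge transformation $\mathsf n(x)\in N$ with $\mathsf n(\infty)=1$ takes $A$ to $F+u$. A local $B_-$-valued solution of $b^{-1}b'=F+u$ thus has the form $b=ge^{xA}\mathsf n(x)$. It follows that the curve
\[
B_-\,g\,e^{xA}=B_-\,\mathsf n(x)^{-1}\in B_-\backslash\check G
\]
is a rational function of $x$ that tends to the base point $o$ at infinity. The curve determines $\mathsf n$, and hence $u$.

In a projective embedding, a rational orbit of $e^{xA}$ can involve only one eigenvalue of $A_s$. So the curve lies in the connected component of $o$ in the fixed locus of $A_s$. This component is the flag variety of the centralizer of $A_s$, and $A$ acts on it as a regular nilpotent element.

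If $\mu$ is regular, the component is a point, and $k=0$. Otherwise $\mu$ is orthogonal to exactly one positive root, and the component is $\mathbb P^1$. The complement of $o$ in it is a single orbit of $e^{xA}$. Hence a nonconstant $u$ is unique up to translation of $x$.

The critical point of Lemma \ref{bound} gives such a function $u$. Indeed, its Miura transform is regular on $\CC$ by Lemma \ref{local} and bounded at infinity. Its points $t_j$ are distinct.
\end{proof}

\section{One marked point}

\subsection{From opers to configurations}
For $c\in\CC^r$ let $\Op_\Lambda(c)$ be the scheme of opers of the form
\[
q_j=c_j+\sum_{m=1}^{d_j}q_{j,m}x^{-m}
\]
that have type $\Lambda$ at $0$.

\begin{theorem}[\cite{FFRy}]\label{ffr}
For every $c$ the scheme $\Op_\Lambda(c)$ is finite of length $\dim V_\Lambda$. If $c=P(\mu)$ with $\mu$ real and regular, then it is reduced and all its points are real.
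\end{theorem}

The main theorem of \cite{FFRy} identifies the ring of this scheme with the image in $\operatorname{End}V_\Lambda$ of the shift of argument algebra of a regular element of $\g$, and shows that the action is cyclic. For real regular $\mu$ the coordinates $q_{j,m}$ act by real operators that are symmetric for $S$ (see also \cite{Lu}). This gives the second sentence.

The scheme $\Op_\Lambda(0)$ is finite and invariant under rescaling. So at its points $q_{j,m}=0$ for $m<d_j$. By homogeneity, the points of $\Op_\Lambda(c)$ stay bounded when $c$ stays bounded.

The next lemma is the usual passage from opers to Miura opers, cf.\ \cite{FFT}.

\begin{lemma}\label{miura}
Let $\mu$ be regular and $q\in\Op_\Lambda(P(\mu))$. There are unique monic polynomials $y_1,\dots,y_r$ such that
\begin{equation}\label{u}
q=q[u],\qquad u=\mu-\frac\Lambda x+\sum_i\alpha_i\frac{y_i'}{y_i}.
\end{equation}
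There is also a holomorphic map $G:\CC\to\check G/N$ whose local lifts satisfy
\begin{equation}\label{curve}
G^{-1}G'\in\sum_ix^{\la\Lambda,\alpha_i^\vee\ra}F_i+\Lie B,\qquad \Delta_i(G)=y_i\,e^{\mu(\omega_i)x}.
\end{equation}
If $\mu$ and $q$ are real, then the $y_i$ are real and $G$ can be chosen real.
\end{lemma}

\begin{proof}
Consider the equation $G_0^{-1}G_0'=F+\sum q_jI_j$. At infinity its right side is $N$-conjugate to $F+\mu$, which is $N_-$-conjugate to $\mu$. So there is a formal solution $G_0=e^{\mu x}x^{\nu'}C(1/x)$, with $C(0)\in N_-N$.

The monodromy is conjugate to the product of two Stokes factors, lying in opposite maximal unipotent subgroups, and an element of the torus \cite{Bo}. The monodromy is central, so both Stokes factors are trivial and $C$ converges. Since $q$ has type $\Lambda$, the function $G=G_0x^\Lambda$ defines a holomorphic map $\CC\to\check G/N$, and it satisfies the first condition in (\ref{curve}). The functions $\Delta_i(G)e^{-\mu(\omega_i)x}$ are entire, nonzero, and of polynomial growth. Hence they are polynomials $y_i$. We make them monic by multiplying $G$ on the left by an element of the torus.

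Put $Y_i=\Delta_i(G)$. The Gauss decomposition is $G=\mathsf n_-\prod Y_i^{\alpha_i}\bmod N$, and (\ref{curve}) gives
\begin{equation}\label{gauss}
\mathsf n_-^{-1}\mathsf n_-'=\sum_ix^{\la\Lambda,\alpha_i^\vee\ra}\prod_lY_l^{-\la\alpha_l,\alpha_i^\vee\ra}\,F_i .
\end{equation}
Thus $b=\mathsf n_-\prod Y_i^{\alpha_i}x^{-\Lambda}$ satisfies $b^{-1}b'=F+u$. Since $b\in G_0N$, we obtain (\ref{u}). Uniqueness is Lemma \ref{local}(3), and it implies that the $y_i$ are real when $\mu$ and $q$ are. By (\ref{gauss}) we can then make $\mathsf n_-$ real, by multiplying on the left by a constant element of $N_-$.
\end{proof}

We color the roots of $y_i$ by $\alpha_i$. We have to show that the resulting configuration avoids $0$ and has no repeated points.

\subsection{No collisions with the marked point}

\begin{proposition}\label{nozero}
Let $\mu$ be real, regular and dominant. Then $y_i(0)\ne0$ for every $q\in\Op_\Lambda(P(\mu))$ and every $i$.
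\end{proposition}

\begin{proof}
Suppose that $y_i(0)=0$. By Theorem \ref{ffr} we may take $G$ real. We will deform the configuration to a critical point that violates the sign rule.

\emph{Step 1: a change of sign.} Let $g_0\in\check G(\RR)$ represent $G(0)$, so that $\Delta_i(g_0)=0$. We claim that $\Delta_i$ takes both signs on every real open neighborhood of $g_0$.

Among the zeros of $\Delta_i$ in the neighborhood choose $g_1\in B_-wB$ with $w$ of minimal length. Then $w\ne1$, so $ws_l<w$ for some simple reflection $s_l$. For $c\ne0$ we have $g_1\exp(cF_l)\in B_-ws_lB$. By minimality, $\Delta_i(g_1\exp(cF_l))\ne0$ for small real $c\ne0$. This function of $c$ is linear, because $F_l^2\mathsf v_i=0$. The claim follows.

\emph{Step 2: a generic translate.} For $g\in\check G$ put $Y_l^g=\Delta_l(gG)$. Exclude those $g$ for which $gG(0)$ is outside the big cell, or the curve $gG$ meets a Schubert cell of codimension at least two. By a dimension count, they lie in a countable union of complex submanifolds of positive codimension. This union meets $\check G(\RR)$ in a set of measure zero. For the remaining $g$, the zeros of the $Y^g_l$ are nonzero and distinct for different $l$, and they are simple by (\ref{curve}).

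Fix a large $s>0$. Choose such a real $g$ so close to $1$ that in the disc $|x|<s$
\[
Y^g_l=y_l^g\,e^{\mu(\omega_l)x+\ep_l(x)},\qquad|\ep_l|\le1 .
\]
Here $y_l^g$ is a real monic polynomial, of the same degree as $y_l$, whose roots are within distance $1$ of those of $y_l$. By Step 1 we can also arrange that \emph{the product of the roots of $y_i^g$ is negative}.

Formula (\ref{gauss}) holds for $gG$, and its coefficients are the derivatives of the $F_l$-components of the meromorphic function $\log\mathsf n_-$. Hence the forms
\begin{equation}\label{forms}
x^{\la\Lambda,\alpha_l^\vee\ra}\prod_m(Y^g_m)^{-\la\alpha_m,\alpha_l^\vee\ra}\,dx
\end{equation}
have no residues.

\emph{Step 3: a change of coordinate.} Let $k=\sum\deg y_l$ and $n=k^2$. Put $Z_a=a$ for $a=1,\dots,n$, and
\[
\eta(X)=-\sum_{a=1}^n\log(1-X/Z_a).
\]
Fix a disc about $0$ on which $\eta$ is univalent and $|\eta|<1$, and substitute $x=s\,\eta(X)$. The roots of the $y_l^g$ become a configuration $T$, invariant under conjugation, with $T_j=O(1/s)$. Since $\eta'(0)>0$, the product of the $T_j$ of color $\alpha_i$ is negative.

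Let $Q_l$ be the monic polynomial whose roots are the $T_j$ of color $\alpha_l$. Up to a constant factor, the form (\ref{forms}) becomes
\[
X^{\la\Lambda,\alpha_l^\vee\ra}\prod_mQ_m^{-\la\alpha_m,\alpha_l^\vee\ra}\prod_a(1-X/Z_a)^{s\la\mu,\alpha_l^\vee\ra}\,e^{\chi_l(X)}\,dX .
\]
The functions $\chi_l$ are holomorphic and real on the real axis. On a smaller fixed disc they are bounded uniformly in $s$.

Choose real numbers $\delta_{a,l}$, equal to zero for $a>\deg Q_l$, such that
\[
\sum_a\frac{\delta_{a,l}}{X-Z_a}=\chi_l'(X)\qquad\text{at the roots of }Q_l .
\]
This is Lagrange interpolation of the function $\chi_l'\prod_{a\le\deg Q_l}(X-Z_a)$ at nodes near $0$. By Cauchy's formula for divided differences, the $\delta_{a,l}$ are bounded as $s\to\infty$.

Define weights $\Lambda_a$ by $\la\Lambda_a,\alpha_l^\vee\ra=s\la\mu,\alpha_l^\vee\ra+\delta_{a,l}$. The vanishing of the residue at the double pole $T_j$ now says exactly that $\partial\Psi/\partial T_j=0$. For large $s$ the conditions (\ref{hyp}) hold. This contradicts Theorem \ref{sign}.
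\end{proof}

\subsection{No collisions among the variables}

\begin{proposition}\label{nocoll}
For $\mu$ outside a countable union of algebraic hypersurfaces, and every $q\in\Op_\Lambda(P(\mu))$, the nonzero roots of $y_1\cdots y_r$ are simple.
\end{proposition}

\begin{proof}
Fix $k$ and the colors. Let $\mathcal Y$ be the set of pairs $(\mu,t)$ such that $\mu$ is regular, $t_1=t_2\ne0$, and
\[
q[u]\in\Op_\Lambda(P(\mu))\qquad\text{for}\qquad u=\mu-\frac\Lambda x+\sum_j\frac{\beta_j}{x-t_j}.
\]
This set is constructible and invariant under $(\mu,t)\mapsto(s\mu,t/s)$. Its fibers over $\h^*$ are finite. We must show that its image in $\h^*$ is not dense.

Suppose that a component of $\mathcal Y$ dominates $\h^*$. On it, $t_1$ is a nonzero algebraic function of $\mu$, homogeneous of degree $-1$. The constant term of its minimal polynomial is a nonzero rational function of negative degree. Such a function has a pole along some hypersurface. Let $\mu_0\notin\Sigma$ be a generic point of this hypersurface. Then there is a sequence in $\mathcal Y$ with $\mu\to\mu_0$ and $t_1\to\infty$.

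Pass to a subsequence along which each $t_j-t_1$ converges or tends to infinity. The functions $u(x+t_1)$ converge to a function of the form $u_\infty=\mu_0+\sum\beta_j/(x-t_j')$, in which $t_1'=t_2'=0$. The coefficients $q_{j,m}$ are bounded, so $q[u](x+t_1)$ converges to the constant $P(\mu_0)$. Hence $q[u_\infty]$ is constant, which contradicts Proposition \ref{const}.
\end{proof}

\subsection{Proof of Theorem \ref{one}}
Choose a real regular dominant $\mu$ to which Proposition \ref{nocoll} applies. By Theorem \ref{ffr} and Propositions \ref{nozero} and \ref{nocoll}, we obtain $\dim V_\Lambda$ different configurations with distinct nonzero coordinates. They are critical for $\Phi_\mu^\Lambda$, because the coefficients in (\ref{gauss}) have no residues.

These critical points are nondegenerate. By Lemma \ref{local}(1) and (2), a vector in the kernel of the Hessian gives a tangent vector to the reduced finite scheme $\Op_\Lambda(P(\mu))$. That tangent vector is zero, so the original vector is zero by Lemma \ref{local}(3).

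Next we use Varchenko's theorem \cite{V} on the rational Gaudin model without a linear term. It says that the Bethe vector of a nondegenerate critical point has Shapovalov square equal to a nonzero constant times the Hessian, and that the Bethe vectors of different nondegenerate critical configurations are orthogonal.

Apply this to the weight $\Lambda$ at $0$ and a dominant integral weight $s\mu+O(1)$ at the point $s$. As $s\to\infty$, the master function tends to $\Phi^\Lambda_\mu$ up to a constant, so our critical points persist. By the product formula of \cite[Section 3]{FRV}, a PBW monomial with $m$ factors acting in the second module has coefficient $O(s^{-m})$ in the Bethe vector. The Shapovalov pairing of monomials with $m$ and $m'$ factors is $O(s^{(m+m')/2})$. So only the terms with $m=m'=0$ survive in the limit. Thus the vectors $\Theta^0(t)$ are pairwise orthogonal and have nonzero squares. There are $\dim V_\Lambda$ of them, and they form a basis.

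The existence of such a basis from nondegenerate critical points is a constructible condition on $\mu$, and it is open in the classical topology. Hence it holds outside a hypersurface. For regular $\mu$ there are no further critical points, by Lemma \ref{local} and Theorem \ref{ffr}. \qed

\medskip
Call a regular $\mu$ \emph{good} if the conclusion of Theorem \ref{one} holds for all the weights $\Lambda_a$ and all $w\mu$, $w\in W$. For good $\mu$, a count of points shows that each $\Op_{\Lambda_a}(P(\mu))$ is reduced and that all its points come from critical points of $\Phi^{\Lambda_a}_\mu$.

\section{Completeness on an elliptic curve}

\subsection{Large values of $\xi$}\label{large}
Let $\mu$ be good. For each $a$ choose a critical point $x^{(a)}$ of $\Phi^{\Lambda_a}_\mu$, and let $\nu_a$ be the weight of $\Theta^0(x^{(a)})$. Exactly $d$ such choices satisfy $\sum\nu_a=0$. For these, the vectors $\bigotimes_a\Theta^0(x^{(a)})$ form a basis of $V[0]$.

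Put $\xi=s\mu$, and write the variables of the $a$th cluster as $t_j=z_a+x_j/s$. Up to a constant, $\Phi=\sum_a\Phi_\mu^{\Lambda_a}+O(1/s)$, holomorphically in $1/s$. So each of the $d$ choices extends to a family of nondegenerate critical points of $\Phi$. A factor $\sigma$ that joins two points of the same cluster, or joins such a point to its own $z_a$, has order $s$. All other factors are bounded. Therefore, along these families,
\begin{equation}\label{asym}
s^{-k}\Theta(t,\lambda)\longrightarrow\bigotimes_a\Theta^0(x^{(a)}),\qquad q_j[u_{t,\xi}](x_0)=P_j(\xi)+O(s^{d_j-1}),
\end{equation}
locally uniformly in $\mu$ and $\lambda$.

Let $D$ be a matrix differential operator of order $m$. By (\ref{asym}), the limit of $s^{-k-m}e^{-\xi(\lambda)}D\psi_{t,\xi}$ is the principal symbol of $D$ at $(\lambda,\mu)$, applied to a basis vector. This proves the following lemma.

\begin{lemma}\label{symbol}
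A differential operator that kills all Bethe eigenfunctions is zero. The operator $\HH_j(x_0)-P_j(\partial_\lambda)$ has order less than $d_j$.
\end{lemma}

Let $b_1=1,\dots,b_{|W|}$ be a homogeneous basis of $\CC[\h^*]$ over $\CC[\h^*]^W$, and put $J\psi=(b_m(\partial_\lambda)\psi)_m$. Suppose that $\HH_j(x_0)\psi=c_j\psi$ for all $j$. By Lemma \ref{symbol} and induction on the order, every derivative of $\psi$ is a linear expression in $J\psi$. Thus
\begin{equation}\label{pf}
d(J\psi)=\mathcal A(\lambda,c)\,J\psi,
\end{equation}
where $\mathcal A$ is a matrix of one-forms, holomorphic on $\mathcal U$ and polynomial in $c$. In particular, this system has at most $|W|d$ independent solutions.

\subsection{The fibers of $\pi$}

\begin{lemma}\label{fiber}
The map $\pi$ is finite. For $c$ in a nonempty classically open subset of $\CC^r$, the fiber $\pi^{-1}(c)$ has exactly $d$ points. Each of them is the eigenvalue of $|W|$ linearly independent Bethe eigenfunctions, attached to nondegenerate critical points.
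\end{lemma}

\begin{proof}
An element $q\in\mathcal L$ is determined by the numbers $c_j=q_j(x_0)$ and by the coefficients $q^a_{j,m}$ of $(x-z_a)^{-m}$ in $q_j$. Put $\bar c_j=s^{-d_j}c_j$ and $\bar q^a_{j,m}=s^{m-d_j}q^a_{j,m}$. Then
\begin{equation}\label{resc}
s^{-d_j}q_j(z_a+x/s)=\bar c_j+\sum_m\bar q^a_{j,m}x^{-m}+O(1/s),
\end{equation}
where the remainder is regular at $x=0$ and linear in $\bar c,\bar q$. So as $s\to\infty$, the equations for type $\Lambda_a$ at $z_a$ tend to the equations of $\Op_{\Lambda_a}(\bar c)$.

Take a sequence in $\Op$, together with scales $s\to\infty$ for which $\bar c$ is bounded. We claim that $\bar q$ is bounded. If not, pass to a subsequence and increase $s$ until the largest $|\bar q^a_{j,m}|$ with $m<d_j$ equals $1$. Then $\bar c\to0$. In the limit we obtain a point of some $\Op_{\Lambda_a}(0)$ with $q_{j,m}\ne0$ for some $m<d_j$, which is impossible. The same argument excludes an unbounded sequence with bounded $c$. So $\pi$ is a proper map of affine varieties, and hence it is finite.

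Now let $c=P(s\mu)$, with $\mu$ good and $s$ large. Every point of $\pi^{-1}(c)$ is close, after rescaling, to a point of $\prod_a\Op_{\Lambda_a}(P(\mu))$. This scheme is reduced, so its equations have an injective differential. Hence each of its points is close to at most one point of $\pi^{-1}(c)$.

If $u=\mu-\nu_a/x+O(x^{-2})$, then the coefficient of $x^{-1}$ in $q_j[u]$ is $-dP_j(\mu)(\nu_a)$. The residue theorem $\sum_aq^a_{j,1}=0$ thus forces $\sum\nu_a=0$. Therefore $\pi^{-1}(c)$ has at most $d$ points.

Fix $w\in W$. By (\ref{asym}) and the inverse function theorem, each of the $d$ families near $w\mu$ contains a member with $\xi=s\,w\mu+O(1)$ and $q[u_{t,\xi}](x_0)=c$. These $d$ opers are different, because their limits (\ref{resc}) are different by Lemma \ref{local}(3). So the fiber has $d$ points, and each of them carries one Bethe eigenfunction for every $w$.

These $|W|d$ functions are linearly independent. Indeed, after rescaling, their vectors $J\psi$ at a fixed $\lambda$ tend to $(b_m(w\mu))_m\otimes\bigotimes_a\Theta^0(x^{(a)})$. The matrix $(b_m(w\mu))_{m,w}$ is invertible, and for each $w$ the second factors form a basis of $V[0]$. All the estimates are locally uniform in $\mu$, so the conclusions hold on an open set of $c$.
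\end{proof}

\subsection{The dimension of the variety of opers}
The number of equations defining $\Op$ equals $\dim\mathcal L$. So we still have to exclude components of dimension less than $r$.

\begin{lemma}\label{dim}
The variety $\Op$ has dimension at least $r$ at each point.
\end{lemma}

\begin{proof}
Let $q\in\Op$, and let $G_0^{-1}G_0'=F+\sum q_jI_j$ locally. Choose two close unmarked points $x_1\ne x_2$. The Borel subgroups $G_0(x_l)BG_0(x_l)^{-1}$, $l=1,2$, are opposite. Indeed, after conjugation by the torus, $G_0(x_1)^{-1}G_0(x_2)$ is close to $\exp F$, and $\exp F$ takes $B$ to an opposite Borel subgroup.

Deform $q$ in the space of elliptic tuples in which $q_j$ has poles of order at most $d_j$ at $z_1,\dots,z_n,x_1,x_2$. This space has dimension $(n+2)\dim B$.

Near $x_l$, a small deformation is equivalent, by a gauge transformation close to $1$, to
\[
F+\frac{\mathsf b_l}{x-x_l}+(\text{a holomorphic function with values in }\Lie B),
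\]
where $\mathsf b_l\in\Lie B$ is small and depends holomorphically on the deformation. To see this, use $\exp\sum_{m\ge1}X_m(x-x_l)^{-m}$, where $X_m$ has components only of height at least $m$. The terms to be removed have pole order $m+1$ and height at least $m$. The linearized equations are triangular in $m$, with diagonal terms $-mX_m$. So the implicit function theorem applies.

Impose type $\Lambda_a$ at each $z_a$, which is $n\dim B$ equations. Impose also $\mathsf b_1\in\Lie N$, which is $r$ equations. What remains has dimension at least $2\dim B-r=\dim\check G$.

Let $A_1,A_2\in\check G$ be the monodromies along the two periods. Since $\sum\Lambda_a$ is in the root lattice, the central monodromies at the $z_a$ have product $1$. Thus $A_1$ and $A_2$ commute exactly when $M_1M_2=1$, where $M_l$ is the monodromy at $x_l$. By Richardson's theorem \cite{R}, the variety of commuting pairs in $\check G^2$ is irreducible of dimension $\dim\check G+r$. So the locus $M_1M_2=1$ has dimension at least $r$ at $q$.

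We have $M_l=g_l\,e^{2\pi\ii\mathsf b_l}g_l^{-1}$, with $g_l$ close to $G_0(x_l)$. Thus $M_1$ lies in the unipotent radical of a Borel subgroup, and $M_2$ lies in an opposite Borel subgroup. Therefore $M_1M_2=1$ implies $M_1=M_2=1$, and hence $\mathsf b_1=\mathsf b_2=0$. The deformed oper is then regular at $x_1$ and $x_2$, so the locus lies in $\Op$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Part (2) follows from Lemmas \ref{fiber} and \ref{dim}. In particular, every component of $\Op$ maps onto $\CC^r$.

The substitution $(t_j,\xi)\mapsto(t_j+\tau,\xi-2\pi\ii\beta_j)$ preserves both $u_{t,\xi}$ and $\psi_{t,\xi}$. Regard the $t_j$ as points of the elliptic curve, and replace $\xi$ by the elliptic function $u_{t,\xi}$. The critical points then form an algebraic variety, with an algebraic map to $\Op$. The Hessian is a regular function on this variety. At a fixed $\lambda$, the entries of $e^{-\xi(\lambda)}J\psi_{t,\xi}$ are algebraic sections of one line bundle on it.

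Hence the set of $q\in\Op$ that carry $|W|$ independent Bethe eigenfunctions from nondegenerate critical points is constructible. By Lemma \ref{fiber} it contains a classically open part of each component. So it contains a dense Zariski open set. For $c$ outside a hypersurface, the fiber $\pi^{-1}(c)$ consists of $d$ points of this set. Their eigenspaces are independent, and by (\ref{pf}) the sum of their dimensions is at most $|W|d$. This proves (3) and (4).

A noncommutative polynomial $D$ in the $\HH_j(x)$ multiplies $\psi_{t,\xi}$ by $f(q[u_{t,\xi}])$, where $f$ is the corresponding polynomial function on $\mathcal L$. Every polynomial function arises in this way. By (3) and Lemma \ref{symbol}, $D=0$ if and only if $f$ vanishes on $\Op$. So the algebra is commutative and isomorphic to $\CC[\Op]$, and $\Sol(q)=0$ for $q\notin\Op$.

Finally, any $q\in\Op$ is a limit of opers with nonzero eigenfunctions $\psi$. Normalize $J\psi$ to have norm one at the center of $\mathcal U$. By (\ref{pf}), a subsequence converges to a nonzero element of $\Sol(q)$. \qed

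\section{Application: the conjecture of Felder and Varchenko}

Let $U$ be a finite dimensional irreducible $\g$-module with $U[0]\ne0$. The trigonometric Calogero-Moser operator with spin is
\[
H_{\rm trig}=-\triangle+\sum_{\alpha\in R_+}\frac{\pi^2(\alpha,\alpha)}{\sin^2\pi\alpha(\lambda)}\,e_\alpha f_\alpha .
\]
Let $E(\xi)$ be the space of its $U[0]$-valued eigenfunctions, with eigenvalue $-(\xi,\xi)$, that equal $e^{\xi(\lambda)}$ times a power series in the variables $e^{-2\pi\ii\alpha_i(\lambda)}$. Our $\xi$ is $2\pi\ii$ times that of \cite{FV2}.

By \cite[Theorems 2.1 and 5.1]{FV2}, for generic $\xi$ the space $E(\xi)$ has dimension $\dim U[0]$ and contains the trigonometric Bethe eigenfunctions. These are obtained from our formulas by taking $n=1$ and replacing $\theta(x)$ with $\sin\pi x$. Conjecture 5.2 of \cite{FV2} asserts that they span $E(\xi)$.

\begin{theorem}
For every simple $\g$, every finite dimensional irreducible $U$, and generic $\xi$, the trigonometric master function has $\dim U[0]$ nondegenerate critical points whose Bethe eigenfunctions form a basis of $E(\xi)$.
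\end{theorem}

\begin{proof}
The construction of Section \ref{large} applies without change to $\theta(x)=\sin\pi x$. For $\xi$ in a nonempty open set it gives $\dim U[0]$ nondegenerate critical points whose vectors $\Theta(t,\lambda)$ at a fixed generic $\lambda$ are independent. In the variables $e^{2\pi\ii t_j}$ all the equations are algebraic. So this is a constructible condition on $\xi$, and it holds outside a hypersurface.
\end{proof}

The conjecture is formulated in \cite{FV2} in a setting that also allows infinite dimensional highest weight modules. We make no claim about those, since Lemma \ref{psd} and Theorem \ref{ffr} need a dominant highest weight.

The same argument applies with $\theta(x)=x$ and $\sigma_w(x)=1/x$, with no restriction on the total weight. This is the rational Gaudin model with a twist $\xi\in\h^*$, studied in \cite{FFT}.

\begin{corollary}
For every $\g$, every $V$, all distinct $z_1,\dots,z_n\in\CC$, and $\xi$ outside a hypersurface, $V$ has a basis of Bethe vectors of the twisted rational Gaudin model, attached to nondegenerate critical points.
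\end{corollary}

\section{Appendix: The higher Hamiltonians}

We prove Proposition \ref{ham}. The argument is that of Feigin, Frenkel and Reshetikhin \cite{FFRe}. It was carried over to elliptic curves, for the quadratic Hamiltonians, by Kuroki and Takebe \cite{KT2}.

\subsection{Wakimoto modules}
Consider the Fock space of the fields $a_\alpha,a_\alpha^*$, $\alpha\in R_+$, with $a_\alpha(y)a^*_\alpha(y')\sim1/(y-y')$. Every $u\in\h^*((y))$ makes it a module over $\widehat\g$ at the critical level. The current $X(y)$ of a weight vector $X\in\g$ is a normally ordered polynomial in $a$, $a^*$, $\partial a^*$ and $u$. It has the same weight as $X$, where $a_\alpha$ and $a^*_\alpha$ have weights $\alpha$ and $-\alpha$. For $h\in\h$,
\[
h(y)=-\sum_\alpha\alpha(h):\!a^*_\alpha(y)a_\alpha(y)\!:-\ \la u(y),h\ra .
\]
We use the following facts from \cite{FFRe,F}.
\begin{enumerate}
\item[(a)] If $u=-\Lambda/y+O(1)$, the polynomials in the zero modes of the $a^*_\alpha$ form the contragredient Verma module. It contains $V_\Lambda$ and is killed by $y\g[[y]]$.
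\item[(b)] If $u=\alpha_i/y+u_0(y)$ with $(u_0(0),\alpha_i)=0$, then the $i$th screening vector is killed by $\g[[y]]$.
\item[(c)] If $u$ is regular, the Fock vacuum is killed by $\g[[y]]$. The resulting map from the vacuum module of $\widehat\g$ sends the $j$th Segal-Sugawara vector to $q_j[u](0)$ times the Fock vacuum.
\end{enumerate}

\subsection{Proof of Proposition \ref{ham}}
Let $t$ be critical. By continuity we may assume that $x$ differs from the $t_j$. Place Fock spaces at the points $z_a$, $t_j$ and $x$, with the module structures given by the expansions of $u_{t,\xi}$. Define correlation functions $\la\cdots\ra$ as $e^{\xi(\lambda)}$ times the sum over Wick contractions, with propagator $\sigma_{\alpha(\lambda)}(y-y')$ between $a_\alpha(y)$ and $a_\alpha^*(y')$.

Insert $m\in V$ at the $z_a$, the screening vectors at the $t_j$, and the vacuum at $x$. The result is $\pm S(m,\psi_{t,\xi}(\lambda))$, with a fixed sign. This is the free field form of $\Theta$ \cite{KT1,KT2}.

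Let $X\in\g$ have weight $\gamma$. Since $u_{t,\xi}$ is elliptic, a correlation function with an extra insertion $X(y)$ is meromorphic in $y$, with multipliers $1$ and $e^{2\pi\ii\gamma(\lambda)}$. Its Laurent expansions at the given points express the action of $\widehat\g$.

Suppose that all the points lie in a horizontal strip of height less than $\operatorname{Im}\tau$, and integrate over a period of length $1$ just below them. The Fourier series of $\sigma$ gives
\[
\int\sigma_w(y_1-y)\,\sigma_w(y-y_2)\,dy=\partial_w\sigma_w(y_1-y_2).
\]
Also $\int u_{t,\xi}\,dy=\xi$, and $\sigma_w(y)=1/y-\zeta(w)+O(y)$. Hence, for $h\in\h$,
\begin{equation}\label{ward}
\int\la h(y)\cdots\ra\,dy=\Big(-\partial_h+\sum_{\alpha\in R_+}\alpha(h)\,\zeta(\alpha(\lambda))\Big)\la\cdots\ra .
\end{equation}
Up to sign, the left side is the sum of the residues of $\zeta(y-x)\la h(y)\cdots\ra$ at the given points. In that form, (\ref{ward}) holds for all positions of the points, by analytic continuation.

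Now insert at $x$ the image of a vector $(X\otimes y^{-l})\mathsf w$ of the vacuum module, where $l\ge1$. Multiply the correlation function of $X(y)$ and $\mathsf w$ by the $(l-1)$st derivative of $\sigma_{-\gamma(\lambda)}(y-x)$, or of $\zeta(y-x)$ if $\gamma=0$. Apply the residue theorem. By (b), the points $t_j$ contribute nothing. By (a), the points $z_a$ contribute the action of $X$ on the factors of $m$. The remaining terms at $x$ involve vectors of smaller degree. For $\gamma=0$ and $l=1$ there is also the term (\ref{ward}).

None of the coefficients in these relations depends on $t$ or $\xi$. By induction on the degree, inserting any weight zero vector of the vacuum module at $x$ therefore amounts to applying to $\psi_{t,\xi}$ a differential operator independent of $(t,\xi)$. Its coefficients have poles only where some $\alpha(\lambda)$ belongs to the lattice. Let $\HH_j(x)$ be the operator obtained from the $j$th Segal-Sugawara vector. The required identity is then (c). \qed

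\end{document}
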